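# Small orbits of finite p-groups on projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite $p$-group act on a projective variety of dimension $n\ge1$, and let $v$ be the $p$-adic valuation of the Euler characteristic of an equivariant coherent sheaf. We prove that there is an orbit of length $p^e$ with
$$e\le 2v+2\sum_{d=1}^n\Big\lfloor\frac d{p-1}\Big\rfloor\qquad\text{and}\qquad e\le 33\log_2(4n)\Big(v+\Big\lfloor\frac n{p-1}\Big\rfloor\Big).$$
There is no hypothesis on the structure of the group, the dimension, the singularities or the characteristic. The coefficient $2$ of $v$ in the first bound is optimal, and the second bound is optimal up to a factor $O(\log n)$. We also show that every finite $p$-subgroup of the Cremona group $\mathrm{Cr}_n(\mathbb C)$ has an abelian subgroup of index at most $(8n)^{16n}$.

## 1. Introduction

Throughout, $k$ is an algebraically closed field, $p$ is a prime, and $\nu$ is the $p$-adic valuation. A *variety* is a quasi-projective $k$-scheme, possibly reducible or non-reduced. Unless stated otherwise, $G$ is a finite $p$-group. A *$G$-sheaf* is a $G$-equivariant coherent sheaf. For a $G$-variety $X$, put
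$$e_G(X)=\min_{x\in X(k)}\log_p|Gx|.$$
Thus $e_G(X)=0$ exactly when $G$ has a fixed point. For an integer $n\ge 0$, put
$$m=\Big\lfloor\frac n{p-1}\Big\rfloor,\qquad M=m+\nu(m!)\le\frac{mp}{p-1}\le 2m .$$

### Previous results

Let $X$ be projective of dimension $n$, let $\mathcal F$ be a $G$-sheaf, and let $v=\nu(\chi(X,\mathcal F))$.

1. Haution [H1, Theorem 1.2.1] proved that $v=0$ implies $e_G(X)=0$ in three cases: $G$ is cyclic, $\operatorname{char}k=p$, or $n<p-1$. The implication fails in general. Xu [X] deduced that finite $p$-subgroups of $\mathrm{Cr}_n(\mathbb C)$ are abelian for $p>n+1$.

2. Kollár and Zhuang [KZ, §3] proved that $e_G(X)\le v+m$ when $G$ is **abelian**, $X$ is smooth, $\mathcal F=\mathcal O_X$ and $\operatorname{char}k\ne p$. Their example of a non-abelian $2$-group acting on a rational surface shows that commutativity is needed. For abelian groups, the restrictions that Chern numbers impose on the existence and dimension of the fixed locus are determined in [H2].

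3. For non-abelian groups, the strongest general result I know is in [H3]. Suppose that $X$ is smooth and connected, $n>0$, $\operatorname{char}k\neq p$, and some Chern number has valuation $c$. Then $G$ acts through a subgroup of $\mathrm{GL}_{p^cn}(k)$. It follows that the image of $G$ has an abelian subgroup of index dividing $(p^cn)!$, and that
$$e_G(X)\le c+\nu\big((p^cn)!\big).$$
This is good when $c$ is very small. But for $\mathcal F=\mathcal O_X$, Riemann–Roch gives only $c\le v+m$, so the resulting bound on $e_G(X)$ is exponential in $v+m$.

4. By Prokhorov–Shramov [PS] and Birkar [B], finite subgroups of $\mathrm{Cr}_n(\mathbb C)$ have abelian subgroups of bounded index. The proof gives no explicit constant. For $2$-groups, item 3 gives the doubly exponential bound $2^{n2^n}$.

Bresciani, Reichstein and Vistoli have also announced work on the Cremona dimension of $p$-groups [V]. I have not seen its precise statements.

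### New results

Put $J(0)=0$, and $J(a)=8a\log_2(4a)$ for integers $a\ge1$.

**Theorem 1.** *Let a finite $p$-group $G$ act on a projective variety $X$ of dimension at most $n$, where $n\geq1$. Let $\mathcal F$ be a $G$-sheaf with $\chi(X,\mathcal F)\neq0$. Put $v=\nu(\chi(X,\mathcal F))$ and $a=2v+M$. Then:*

*(a)* $\displaystyle e_G(X)\le 2v+2\sum_{d=1}^n\lfloor d/(p-1)\rfloor$;

*(b)* $e_G(X)\le a+J(a)$;

*(c)* $e_G(X)\le 33\log_2(4n)\,(v+m)$.

Haution's theorem for $n<p-1$ is the case $v=m=0$ of each part. Part (c) extends the Kollár–Zhuang inequality to all $p$-groups, all projective varieties and all equivariant sheaves, at the cost of a factor $O(\log n)$.

**Theorem 2.** *(a) In Theorem 1, assume that $\operatorname{char}k\ne p$, that $X$ is smooth and connected, and that $G$ acts faithfully. Then $G$ has an abelian subgroup of index at most $p^{J(a)}$.*

*(b) Let $X$ be a rationally connected variety of dimension $n\geq1$ in characteristic $0$. For every prime $p$, every finite $p$-subgroup of $\operatorname{Bir}(X)$ has an abelian subgroup of index at most*
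$$p^{J(M)}\le(8n)^{16n}.$$

The proof uses neither the minimal model program nor boundedness of Fano varieties. In Theorems 1 and 2(a), for smooth $X$, one may also take $v$ to be the valuation of any nonzero Chern number (Remark 2.3).

**Corollary 3.** *Let $\Gamma$ be any finite group acting on a projective variety $X$ of dimension at most $n$, and let $\mathcal F$ be a $\Gamma$-sheaf. Let $T_d=\prod_p p^{\lfloor d/(p-1)\rfloor}$ be the $d$-th Todd denominator. Then the greatest common divisor of the orbit lengths divides*
$$\big(T_1\cdots T_n\,\chi(X,\mathcal F)\big)^2.$$

Section 8 shows the following about sharpness.

- Theorem 1(a) is attained for every $v$ when $1\le n<p-1$. For $p\ge5$ it is attained by faithful actions on smooth surfaces with $\mathcal F=\mathcal O_X$.
- In the first dimension not covered by [H1], namely $n=p-1$, it says that $p\nmid\chi(X,\mathcal F)$ forces an orbit of length at most $p^2$. This is optimal for every odd $p$.
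- The right side of Theorem 1(c) cannot be lowered below $v+m$, and the uniform bound in Theorem 2(b) cannot be lowered below $2^n$.

I do not know whether the logarithmic factors can be removed. The numerical constants in (b) and (c) are not optimized.

### Method

Part (a) is proved by dividing by one central element at a time, while allowing the sheaf to be linearized only for a central extension. For (b), a Hilbert polynomial argument shows that every subquotient with cyclic centre of a suitable acting group has a small faithful representation. Group theory then produces a large abelian subgroup.

Several devices come from [H1]: the generic twist, tensoring with the dual of a cohomology representation, and the congruence $\sum_{i<p} L^i\equiv(L-1)^{p-1}\pmod p$. Proposition 5.4 is an analogue, for subquotients and singular varieties, of the embedding theorem of [H3]. Its proof is different and does not use essential dimension.

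## 2. Preliminaries

Let $K^G(X)$ be the Grothendieck group of $G$-sheaves. Let $\Phi_d(X)$ be the subgroup generated by sheaves whose support has dimension at most $d$. Call a $G$-variety *$G$-integral* if it is nonempty and reduced and $G$ is transitive on its irreducible components. For projective $X$, set
$$v_G(X)=\min\{\nu(\chi(x)) : x\in K^G(X)\}.$$
This minimum is attained by a $G$-sheaf. For $X=\varnothing$ we have $v_G(X)=e_G(X)=\infty$.

We use three standard facts.

**(K1)** Push-forward along equivariant morphisms of projective varieties preserves $\chi$. So a $G$-morphism $Y\to X$ gives $v_G(X)\le v_G(Y)$. Also $v_H(X)\le v_G(X)$ for $H\subset G$.

**(K2)** If $Z\subset X$ is closed and $G$-stable, then
$$K^G(Z)\to K^G(X)\to K^G(X\smallsetminus Z)\to0$$
is exact [T, Theorem 2.7].

**(K3)** Every $G$-sheaf has a finite filtration by $G$-subsheaves whose quotients are sheaves on $G$-integral closed subvarieties of its support. Indeed, some product of the ideals of such subvarieties annihilates it.

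When $\operatorname{char}k\ne p$, the irreducible representations of a $p$-group over $k$ are monomial and have the same degrees as over $\mathbb C$. In particular these degrees are powers of $p$.

**Lemma 2.1.** *Assume $\operatorname{char}k\ne p$. If a normal subgroup $N\subset G$ acts trivially on a nonempty projective $G$-variety $X$, then $v_{G/N}(X)\le2v_G(X)$.*

*Proof.* Choose $\mathcal F$ with $\nu(\chi(\mathcal F))=v:=v_G(X)$. It is a direct sum of $G$-sheaves indexed by the $G$-orbits on $\operatorname{Irr}(N)$. We may therefore assume that only one orbit occurs. Let this orbit consist of $s$ representations of degree $d$, and let $\Sigma$ be their sum.

Some irreducible $G$-constituent $V$ of the cohomology of $\mathcal F$ has $\nu(\dim V)\le v$. As virtual $N$-representations,
$$V=r\Sigma,\qquad \sum_i(-1)^iH^i(X,\mathcal F)=r'\Sigma$$
for nonzero integers $r,r'$. The $G/N$-sheaf $(\mathcal F\otimes V^\vee)^N$ has Euler characteristic $rr's$. This divides $rr's^2d^2=\dim V\cdot\chi(\mathcal F)$, so its valuation is at most $2v$. ∎

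We recall the generic twist from [H1, §3.4]. Let $V=\operatorname{End}(k[G])$, with $G$ acting by left composition. For a $G$-variety $X$, put
$$X^{\rm tw}=(X\times\operatorname{Spec}k(V))/G.$$
This is a variety over $k(V)^G$ which becomes $X_{k(V)}$ over $k(V)$. Pull-back and Galois descent give a map
$$\theta\colon K^G(X)\longrightarrow K_0'(X^{\rm tw})$$
to the Grothendieck group of coherent sheaves. It commutes with push-forward along closed immersions, restriction to open subsets, tensoring with equivariant line bundles, and Euler characteristics. It is **surjective**, by homotopy invariance and localization [H1, §3.4].

**Lemma 2.2.** *Let $Y$ be a projective $G$-variety of dimension at most $n$, and let $Z$ be a $G$-stable closed subvariety with complement $U$. Let $t$ be an integer with $0\le t\le v_G(Z)$. Then $\chi$ induces a homomorphism $\bar\chi\colon K^G(U)\to\mathbb Z/p^t$. For every equivariant line bundle $L$ on $U$ and every $x\in K^G(U)$,*
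$$\bar\chi\big((L-1)^{n+1}x\big)=0.$$

*Proof.* The first assertion follows from (K2). Lift $(L-1)^{n+1}x$ to $y\in K^G(Y)$. On $K_0'(U^{\rm tw})$, the operator $L^{\rm tw}-1$ lowers the filtration by dimension of support, because a line bundle on an integral scheme is generically trivial. So $\theta(y)$ restricts to zero on $U^{\rm tw}$, and hence comes from $K_0'(Z^{\rm tw})$. By surjectivity of $\theta$ for $Z$, we get $\chi(y)\in\chi(K^G(Z))\subset p^t\mathbb Z$. ∎

**Remark 2.3.** By surjectivity of $\theta$, the degree of every zero-cycle on $X^{\rm tw}$ lies in $\chi(K^G(X))$. If $X$ is smooth and projective, its Chern numbers equal those of $X^{\rm tw}$. Hence $v_G(X)\le\nu(c)$ for every Chern number $c$ of $X$.

**2.4. Cyclic quotients.** Assume $\operatorname{char}k\neq p$. Let $X$ be a reduced projective $G$-variety, and let $\sigma$ be a central element of order $p$ in the image of $G$ in $\operatorname{Aut}(X)$. Write
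$$\pi\colon X\to Y=X/\langle\sigma\rangle,\qquad Z=(X^\sigma)_{\rm red}.$$
Since taking $\sigma$-invariants is exact, $\pi$ embeds $Z$ as a closed subvariety of $Y$. Over $U=Y\smallsetminus Z$, the map $\pi$ is an étale cyclic cover. By Kummer theory,
$$(\pi_*\mathcal O_X)|_U\cong\bigoplus_{i=0}^{p-1}L^{\otimes i},$$
where $L$ is the eigensheaf of any chosen nontrivial character of $\langle\sigma\rangle$. The line bundle $L$ is locally generated by a unit of $\pi_*\mathcal O_X$. Both $L$ and the decomposition are $G$-equivariant, because $\sigma$ is central.

## 3. Characteristic p, and abelian groups

The results of this section are mild extensions of those in [H1] and [KZ]. We need them for arbitrary sheaves on singular varieties.

**Lemma 3.1.** *Assume that $G$ is abelian or that $\operatorname{char}k=p$. Let $W$ be $G$-integral of dimension $d$, and let $\mathcal F$ be a $G$-sheaf on $W$ of generic rank $r$. Then there are characters $\lambda_j\colon G\to k^\times$ such that*
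$$[\mathcal F]\equiv\sum_{j=1}^r[\mathcal O_W\otimes\lambda_j]\pmod{\Phi_{d-1}(W)}.$$
*Consequently, for every $G$-variety $X$, the group $\Phi_d(X)$ is generated by classes $[\mathcal O_W\otimes\lambda]$ with $W\subset X$ closed, $G$-integral and of dimension at most $d$.*

*Proof.* Restrict to a dense $G$-stable affine open set on which $\mathcal F$ is locally free. Every nonzero representation of $G$ has an eigenvector. So if $r>0$, there is a nonzero section on which $G$ acts by a character $\lambda_1$. Its non-vanishing locus is nonempty, open and $G$-stable, hence dense. There $\mathcal O\otimes\lambda_1$ is a subbundle of $\mathcal F$. Repeat with the quotient, and apply (K2). The last assertion follows from (K3) by induction on $d$. ∎

**Proposition 3.2.** *If $\operatorname{char}k=p$ and $X$ is projective, then $e_G(X)=v_G(X)$.*

*Proof.* We may assume $X\neq\varnothing$. The structure sheaf of a shortest orbit gives $v_G(X)\le e:=e_G(X)$. For the converse, we show by induction on $d$ that $p^e$ divides $\chi$ on $\Phi_d(X)$. By Lemma 3.1 it suffices to treat $\mathcal O_W$, with $W$ a $G$-integral subvariety of dimension $d$.

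If $d=0$, then $W$ is an orbit. If $d>0$, we use Rost's Frobenius argument (see [H1, §5.3]). The push-forward of $\mathcal O_W$ by the absolute Frobenius is a $G$-sheaf of generic rank $p^d$. It has the same Euler characteristic as $\mathcal O_W$, since $k$ is perfect. By Lemma 3.1,
$$(p^d-1)\chi(\mathcal O_W)\in\chi(\Phi_{d-1}(X))\subset p^e\mathbb Z.$$
Hence $p^e$ divides $\chi(\mathcal O_W)$. ∎

This proves Theorem 1 in characteristic $p$. **From now on, $\operatorname{char}k\ne p$.**

**Proposition 3.3.** *If $G$ is abelian and $X$ is projective of dimension at most $n$, then $e_G(X)\le v_G(X)+m$.*

*Proof.* We induct on the order of the image of $G$ in $\operatorname{Aut}(X)$, for all $n$ at once. We may assume $X\ne\varnothing$. By Lemma 3.1, after replacing $X$ by a closed subvariety, we may assume that $X$ is $G$-integral and that $v_G(X)=\nu(\chi(\mathcal O_X))$. Put $e=e_G(X)$. If the action is trivial, then $e=0$. Otherwise choose $\sigma$ as in 2.4, and use the notation introduced there.

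Let $I$ be the augmentation ideal of the representation ring of $G$. Lemma 3.1, applied to the restrictions of $L$ to $G$-integral subvarieties, gives
$$(L-1)\Phi_d(U)\subset\Phi_{d-1}(U)+I\cdot K^G(U).$$
Also $\sum_{i=0}^{p-1}L^i=(L-1)^{p-1}+pQ(L)$ for a polynomial $Q$ with integer coefficients. Lifting from $U$ to $Y$ by (K2), we obtain
$$[\pi_*\mathcal O_X]=py_1+y_2+y_3+y_4 .$$
Here $y_1\in K^G(Y)$, $y_2\in\Phi_{n-p+1}(Y)$, the class $y_3$ comes from $K^G(Z)$, and $y_4\in I\cdot K^G(Y)$. In particular $\chi(y_4)=0$.

The induction hypothesis applies to all $G$-stable closed subvarieties of $Y$, since $\sigma$ acts trivially on them. We have $e_G(Y)\ge e-1$ and $e_G(Z)\ge e$. Therefore
$$\nu(p\chi(y_1))\ge1+(e-1)-m,\qquad \nu(\chi(y_2))\ge(e-1)-(m-1),\qquad\nu(\chi(y_3))\ge e-m.$$
(If $m=0$, then $y_2=0$.) Thus $\nu(\chi(\mathcal O_X))\ge e-m$. ∎

## 4. Proof of Theorem 1(a)

For a function $f\colon\mathbb Z/p\to\mathbb Z$, write $\Delta f(i)=f(i+1)-f(i)$.

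**Lemma 4.1.** *Suppose that all values of $f$ are divisible by $p^v$ and that $\nu(\sum_if(i))=v$. Then some value of $\Delta^{n+1}f$ is not divisible by $p^{v+m+1}$.*

*Proof.* Let $R=\mathbb Z_{(p)}[T]/(T^p-1)$ and $s=T-1$. This ring has no $p$-torsion, and it is local with maximal ideal $(p,s)$. By hypothesis, $\xi=\sum_if(i)T^{-i}$ is $p^v$ times a unit. The coefficients of $s^{n+1}\xi$ are the values of $\Delta^{n+1}f$.

Expanding $(1+s)^p=1$ shows that $s^p$ is $ps$ times a unit. Write $n=m(p-1)+r$ with $0\le r\le p-2$. Then $s^{n+1}\xi$ is $p^{v+m}s^{r+1}$ times a unit. Finally, $s^{r+1}\ne0$ in $R/p=\mathbb F_p[s]/(s^p)$. ∎

Put $c(n)=2\sum_{d=1}^n\lfloor d/(p-1)\rfloor$, with $c(0)=0$. Theorem 1(a) is the case $C=1$ of the following statement.

**Proposition 4.2.** *Let $X$ be a projective $G$-variety of dimension at most $n$. Let $C\subset G$ be a central subgroup acting trivially on $X$. Let $\mathcal F$ be a $G$-sheaf on which $C$ acts through a character $\lambda$, with $v=\nu(\chi(\mathcal F))<\infty$. Then $e_G(X)\le2v+c(n)$.*

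*Proof.* We induct on $[G:C]$, for all $n$ at once. If $G=C$, then $e_G(X)=0$.

Suppose $G\neq C$. Dividing by $\ker\lambda$, we may assume that $\lambda$ is faithful. One of the quotients in (K3) has Euler characteristic of valuation at most $v$, and $C$ acts on it through $\lambda$. So we may also assume that $X$ is $G$-integral.

Choose $z\in G$ whose image in $G/C$ is central of order $p$. Then $D=\langle C,z\rangle$ is abelian and normal in $G$. The image $\sigma$ of $z$ in $\operatorname{Aut}(X)$ has order $1$ or $p$ and commutes with $G$. Let $\pi\colon X\to Y=X/\langle\sigma\rangle$ be the quotient. Since $D$ acts trivially on $Y$,
$$\pi_*\mathcal F=\bigoplus_{\mu\in\Lambda}\mathcal F_\mu,$$
where $\Lambda$ is the set of the $p$ characters of $D$ that extend $\lambda$.

Let $H\supset D$ be the kernel of the action of $G$ on $\Lambda$. Either $H=G$, or $[G:H]=p$ and $G$ is transitive on $\Lambda$. Since $\lambda$ is faithful, $\Lambda$ generates the character group of $D$. Hence $D$ is central in $H$. Each $\mathcal F_\mu$ is an $H$-sheaf and $[H:D]<[G:C]$, so by induction
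$$e_H(Y)\le2\nu(\chi(\mathcal F_\mu))+c(n)\qquad\text{for all }\mu\in\Lambda.\tag{1}$$

*Case 1: some $\chi(\mathcal F_\mu)$ has valuation at most $v-1$.* The fibres of $\pi$ have at most $p$ points, and $[G:H]\le p$. So (1) gives
$$e_G(X)\le e_H(Y)+2\le2v+c(n).$$
This case always occurs if $H\ne G$, because then every $\chi(\mathcal F_\mu)$ equals $\chi(\mathcal F)/p$.

*Case 2: all $\chi(\mathcal F_\mu)$ are divisible by $p^v$.* Then $H=G$, so $D$ is central in $G$. If $\sigma=1$, then $Y=X$. Some $\chi(\mathcal F_\mu)$ has valuation exactly $v$, and (1) finishes the proof.

Assume $\sigma\ne1$, and take $Z$ and $U$ as in 2.4. We claim that
$$v_G(Z)\le v+m.\tag{2}$$
Fix $\mu_0\in\Lambda$ and a nontrivial character $\varepsilon$ of $D/C$. Put $\mathcal F_i=\mathcal F_{\mu_0\varepsilon^i}$ and $f(i)=\chi(\mathcal F_i)$. Let $L$ be the $\varepsilon$-eigensheaf of $(\pi_*\mathcal O_X)|_U$. As $L$ is locally generated by a unit, multiplication gives $G$-equivariant isomorphisms
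$$L\otimes\mathcal F_i|_U\cong\mathcal F_{i+1}|_U.$$
If (2) failed, Lemma 2.2 with $t=v+m+1$ would give
$$\Delta^{n+1}f(i)\equiv\bar\chi\big((L-1)^{n+1}[\mathcal F_i|_U]\big)=0\pmod{p^{v+m+1}}$$
for every $i$. This contradicts Lemma 4.1, so (2) holds.

In particular $Z\ne\varnothing$. It is a proper $G$-stable closed subset of the $G$-integral variety $X$, so $n\ge1$ and $\dim Z\le n-1$. The central subgroup $D$ acts trivially on $Z$. Decomposing into $D$-eigensheaves, we obtain from (2) a $G$-sheaf on $Z$ on which $D$ acts through a character, and whose Euler characteristic has valuation at most $v+m$. Since $[G:D]<[G:C]$, induction gives
$$e_G(X)\le e_G(Z)\le2(v+m)+c(n-1)=2v+c(n).\qquad∎$$

*Proof of Corollary 3.* We may assume $\chi(\mathcal F)\neq0$. Let $P$ be a Sylow $p$-subgroup of $\Gamma$. For each point $x$ we have $P_x\subset\Gamma_x$, so $\nu(|\Gamma x|)\le\nu(|Px|)$. Hence the greatest common divisor of the orbit lengths has valuation at most $e_P(X)$. For each prime $p$, apply Proposition 4.2, or Proposition 3.2 if $p=\operatorname{char}k$. ∎

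## 5. Small representations of subquotients

Call an integral projective $G$-variety $X$ *$v$-robust* if $v_G(X')\le v$ for every birational $G$-morphism $X'\to X$ with $X'$ integral and projective.

**Lemma 5.1.** *A smooth connected projective $G$-variety $X$ is $v_G(X)$-robust.*

*Proof.* As $X$ is smooth, $K^G(X)$ is the Grothendieck ring of equivariant vector bundles. Let $f\colon X'\to X$ be as in the definition, and write $f_*[\mathcal O_{X'}]=1-y$. The class $y$ has rank zero, so its non-equivariant image satisfies $y^{r+1}=0$ for some $r$. For $x\in K^G(X)$, the projection formula gives
$$\chi\big(X',f^*(x(1+y+\dots+y^r))\big)=\chi\big(X,x(1-y^{r+1})\big)=\chi(X,x).\qquad∎$$

**Lemma 5.2.** *Let $X$ be a projective $G$-variety of dimension at most $n$ with $v_G(X)\le v<\infty$. There exist a subgroup $G_1$ of index $p^j$ with $j\le v$, a $(v-j)$-robust $G_1$-variety $X_1$ of dimension at most $n$, and a $G_1$-morphism $X_1\to X$.*

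*Proof.* Choose a $G$-stable closed subvariety $W\subset X$ of least dimension with $v_G(W)\le v$. By (K3), we may take $W$ to be $G$-integral. Let $X_1$ be a component of $W$, and let $G_1$ be its stabilizer, of index $p^j$.

Let $X_1'\to X_1$ be a birational $G_1$-morphism with $X_1'$ integral and projective. The induced $G$-variety $W'=G\times^{G_1}X_1'$ is a disjoint union of $p^j$ copies of $X_1'$. The map $W'\to W$ is an isomorphism outside a $G$-stable closed subset $Z\subset W$ of smaller dimension. By (K2), the images of $K^G(W')$ and $K^G(Z)$ generate $K^G(W)$. Minimality gives $v_G(Z)>v$, and hence $v_G(W')\le v$.

The Euler characteristic of a $G$-sheaf on $W'$ is $p^j$ times that of its restriction to $X_1'$. Therefore $v_{G_1}(X_1')\le v-j$. ∎

**Lemma 5.3.** *Let $P\in\mathbb Q[t]$ have degree at most $n$. There is an integer $i$ prime to $p$ with $\nu(P(i))\le\nu(P(0))+M$.*

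*Proof.* Let $x_0,\dots,x_n$ be the first $n+1$ positive integers prime to $p$. Lagrange interpolation gives
$$P(0)=\sum_jP(x_j)\prod_{l\ne j}\frac{x_l}{x_l-x_j}.$$
The nodes in a given residue class modulo $p$ form a progression with difference $p$. It has at most $\lceil(n+1)/(p-1)\rceil=m+1$ terms. If $r$ of them precede $x_j$ and $s$ of them follow it, then $r+s\le m$ and
$$\nu\Big(\prod_{l\ne j}(x_l-x_j)\Big)=r+s+\nu(r!\,s!)\le m+\nu(m!)=M.$$
So $\nu(P(0))\ge\min_j\nu(P(x_j))-M$. ∎

A *section* of a group is a quotient of a subgroup.

**Proposition 5.4.** *Let $X$ be a $v$-robust $G$-variety of dimension at most $n$, and let $\bar G$ be the image of $G$ in $\operatorname{Aut}(X)$. Every section $S$ of $\bar G$ with cyclic centre has a faithful irreducible representation of dimension at most $p^{2v+M}$.*

*Proof.* We may assume $S\ne1$. Write $S=H/N$, where $H\subset G$ and $N$ contains the kernel of $G\to\bar G$. Let $z\in S$ be central of order $p$. Since the centre is cyclic, $\langle z\rangle$ is the unique minimal normal subgroup of $S$. It therefore suffices to find an irreducible representation of the required size on which $z$ acts nontrivially.

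*Step 1: a projective image of $X$.* By Galois theory, $S$ acts faithfully on $k(X)^N$. Choose a nonzero $f\in k(X)^N$ with $zf=\zeta f$, where $\zeta$ is a primitive $p$-th root of unity. Let $V$ be the $k$-span of the $S$-orbit of $f$. As $z$ is central, it acts on $V$ by the scalar $\zeta$.

Let $Y$ be the closure of the image of the rational map defined by the linear system $V$. Then $Y$ is a projective $S$-variety of dimension at most $n$, and $\varphi\colon X\dashrightarrow Y$ is $H$-equivariant. The line bundle $\mathcal O_Y(1)$ is $S$-equivariant. The element $z$ acts trivially on $Y$, and by a primitive $p$-th root of unity on $\mathcal O_Y(1)$.

*Step 2: a sheaf on $Y$.* Consider the rational map
$$X\dashrightarrow\prod_{g\in G}Y,\qquad x\mapsto(\varphi(gx))_{g\in G}.$$
It is $G$-equivariant when $G$ permutes the factors by $(h\cdot y)_g=y_{gh}$. The closure $X'$ of its graph is an integral projective $G$-variety, and $X'\to X$ is a birational $G$-morphism. Projection to the factor $g=1$ is a morphism $X'\to Y$. It is $H$-equivariant, because it agrees with $\varphi$ on a dense open set. By (K1) and robustness,
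$$v_H(Y)\le v_H(X')\le v_G(X')\le v.$$
The kernel of $H\to S/\langle z\rangle$ acts trivially on $Y$. So Lemma 2.1 provides an $S/\langle z\rangle$-sheaf $\mathcal E$ on $Y$ with $\nu(\chi(\mathcal E))\le2v$.

*Step 3: twisting.* Apply Lemma 5.3 to the Hilbert polynomial of $\mathcal E$. We obtain $i$ prime to $p$ with $\nu(\chi(\mathcal E(i)))\le2v+M$. The element $z$ acts on every $H^j(Y,\mathcal E(i))$ by a nontrivial scalar. Some irreducible $S$-constituent of these spaces has dimension of valuation at most $2v+M$. That dimension is a power of $p$, so it is at most $p^{2v+M}$. ∎

## 6. From small representations to a large abelian subgroup

We use two classical theorems.

- **Isaacs–Passman** [IP]. If all irreducible character degrees of a finite group divide $p^a$, then the group has an abelian subgroup of index dividing $p^{4a}$.
- **Chermak–Delgado** [I, Theorem 1.41]. A finite group with an abelian subgroup of index $r$ has a characteristic abelian subgroup of index at most $r^2$.

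Proposition 5.4 bounds the *smallest* faithful irreducible degree, whereas Isaacs–Passman requires a bound on *all* degrees. Metabelian sections bridge this gap.

**Proposition 6.1.** *Let $\Gamma$ be a finite $p$-group and $a\ge0$ an integer. Suppose that every section of $\Gamma$ with cyclic centre has a faithful irreducible representation of dimension at most $p^a$. Then $\Gamma$ has an abelian subgroup of index at most $p^{J(a)}$.*

*Proof.* The hypothesis passes to all sections of $\Gamma$.

*Step 1: every irreducible representation $\rho$ of a metabelian section $S$ has dimension at most $p^a$.* Replacing $S$ by $S/\ker\rho$, we may assume that $\rho$ is faithful. Then $S$ has cyclic centre. It now suffices to recall the classical fact that all faithful irreducible representations of $S$ have the same dimension.

To see this, let $A$ be maximal among abelian subgroups containing $[S,S]$. Then $A$ is normal and equals its own centralizer. Let $\tau$ be faithful and irreducible, and let $\lambda$ be a character of $A$ occurring in $\tau$. The stabilizer $S_\lambda$ contains $[S,S]$, so it is normal and fixes every conjugate of $\lambda$. These conjugates are all the constituents of $\tau|_A$. They separate the elements of $A$, because $\tau$ is faithful. So $S_\lambda$ centralizes $A$, and $S_\lambda=A$. By Clifford theory, $\tau=\operatorname{Ind}_A^S\lambda$, and $\dim\tau=[S:A]$ is independent of $\tau$.

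*Step 2: if $\Gamma$ has derived length at most $t+1$, it has an abelian subgroup of index at most $p^{4at}$.* This is clear for $t=0$. For $t\ge1$, apply Step 1 and Isaacs–Passman to $\Gamma/\Gamma''$. We obtain a subgroup $H\subset\Gamma$ of index at most $p^{4a}$ with $H'\subset\Gamma''$. Then $H$ has derived length at most $t$, and we conclude by induction.

*Step 3: bounding the derived length.* We may assume that $\Gamma$ is non-abelian, of derived length exactly $t+1\geq2$.

The group $\Gamma$ embeds in the product of the quotients $\Gamma/\ker\rho$, with $\rho$ irreducible. Each quotient has cyclic centre, so it has a faithful monomial representation of dimension $p^b$ with $b\le a$. It therefore has an abelian normal subgroup whose quotient is a $p$-subgroup of the symmetric group on $p^b$ letters. Such a $p$-subgroup has derived length at most $b$. Hence $t\le a$, and in particular $a\geq1$.

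By Step 2 and Chermak–Delgado, $\Gamma$ has an abelian normal subgroup $B$ of index at most $p^{8at}$. The group $Q=\Gamma/B$ has derived length at least $t$, so $Q^{(t-1)}\ne1$. The derived and lower central series satisfy $Q^{(j)}\subset\gamma_{2^j}(Q)$. Thus $Q$ has nilpotency class at least $2^{t-1}$, and $|Q|\ge p^{2^{t-1}}$. It follows that
$$2^{t-1}\le8at\le8a^2,\qquad\text{so}\qquad t\le2\log_2(4a).$$
Step 2 now gives an abelian subgroup of index at most $p^{8a\log_2(4a)}$. ∎

## 7. End of the proofs

*Proof of Theorem 1(b).* Take $G_1$, $X_1$ and $j$ from Lemma 5.2, and let $\bar G_1$ be the image of $G_1$ in $\operatorname{Aut}(X_1)$. By Propositions 5.4 and 6.1, $\bar G_1$ has an abelian subgroup $A$ of index at most $p^{J(a)}$. By (K1) and Lemma 2.1,
$$v_A(X_1)\le v_{\bar G_1}(X_1)\le2(v-j).$$
Proposition 3.3 gives $e_A(X_1)\le2(v-j)+m$. Therefore
$$e_G(X)\le j+e_{\bar G_1}(X_1)\le j+J(a)+2(v-j)+m\le a+J(a).\qquad∎$$

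**Remark.** If $G$ has derived length at most $\ell$, with $\ell\geq1$, we may use Step 2 of Proposition 6.1 in this proof. This gives the linear bound $e_G(X)\le(4\ell-3)a$.

*Proof of Theorem 1(c).* Put $w=v+m$. If $v\ge nm$, part (a) gives $e_G(X)\le2v+2nm\le4v$, which suffices. Otherwise $1\le w\le(n+1)m\le2n^2$. Since $a\le2w$, part (b) gives
$$e_G(X)\le2w+16w\log_2(8w)\le2w+32w\log_2(4n)\le33w\log_2(4n).\qquad∎$$

*Proof of Theorem 2.* Part (a) follows from Lemma 5.1 and Propositions 5.4 and 6.1.

For (b), regularize the birational action and resolve singularities equivariantly. The group then acts faithfully on a smooth projective rationally connected variety of dimension $n$. Such a variety has $\chi(\mathcal O)=1$, so (a) applies with $v=0$ and $a=M$. If $M=0$, the group is abelian. Otherwise, use $M\le2n$ and
$$M\log_2p\le\frac{np}{(p-1)^2}\log_2p\le\frac{np}{p-1}\le2n.$$
These give $p^{J(M)}\le2^{16n\log_2(8n)}=(8n)^{16n}$. ∎

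## 8. Sharpness

In this section $k=\mathbb C$. Taking a product with a projective space with trivial action raises the dimension without changing $\chi$ or the orbit lengths.

**Example 8.1 (the coefficient 2).** Let $q=p^v$, and let $L$ be a line bundle of degree $q$ on an elliptic curve $E$. The theta group of $L$ [Mu, §23] contains a Heisenberg group $G$ of order $q^3$. This group acts on $E$ through the translations by $E[q]$, and its centre $\mu_q$ acts on $L$ by scalars. We have $\chi(L)=q$, and every orbit has length $q^2$. So $e_G(E)=2v$, and Theorem 1(a) is attained whenever $1\le n<p-1$.

**Example 8.2 (the same with a faithful action and $\mathcal F=\mathcal O_X$).** Keep this notation, with $p$ odd and $v\ge1$. The group $G$ acts faithfully on the ruled surface $P=\mathbb P(\mathcal O_E\oplus L)$. There are disjoint invariant sections $S,S'$ with $S^2=q$ and $K_P\sim-S-S'$.

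The quotient $\bar P=P/G$ is smooth, since it is the quotient of $\mathbb P(\mathcal O_E\oplus L^q)$ by a free action of $E[q]$. Let $\rho\colon P\to\bar P$ be the quotient map, and put $\bar S=\rho(S)$. Then $\rho^*\bar S=qS$ and $\rho_*S=q^2\bar S$, and likewise for $S'$.

Choose a divisor $A$ on $\bar P$ such that $\bar S+2A$ is very ample, and a general $R\in|\bar S+2A|$. By Bertini's theorem, $\rho^*R$ is smooth and transverse to $S$. Put
$$B=\tfrac{q+1}2S+\rho^*A.$$
The divisor $B$ is invariant, and $S+\rho^*R-2B$ is the divisor of an invariant rational function. So $G$ acts on the associated double cover of $P$ branched along $S+\rho^*R$. This cover has only nodes. Let $X$ be its minimal resolution, on which $G$ acts faithfully.

The intersection numbers of $\rho^*A$ with $S$, $S'$ and itself are divisible by $q^2$, and $\chi(\mathcal O_P)=0$. The double cover formula gives
$$2\chi(\mathcal O_X)=B\cdot(B+K_P)\equiv\frac{q(q^2-1)}4\pmod{q^2}.$$
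Hence $\nu(\chi(\mathcal O_X))=v$. Since $X$ maps equivariantly to $E$, we have $e_G(X)\ge2v$. For $p\ge5$ this attains Theorem 1(a).

**Example 8.3 (dimension $p-1$).** Let $p$ be odd, and let
$$X=\{x_0^p+\dots+x_{p-1}^p=y^p\}\subset\mathbb P^p.$$
This is a smooth Fano variety of dimension $p-1$, so $\chi(\mathcal O_X)=1$. Let $\zeta$ be a primitive $p$-th root of unity. Let $G$ be generated by the cyclic shift of the $x_i$ and by $x_i\mapsto\zeta^ix_i$, both fixing $y$. It is the Heisenberg group of order $p^3$ and exponent $p$.

Suppose that a subgroup of order $p^2$ fixes a point of $X$. This subgroup contains the centre, which scales all the $x_i$ simultaneously. So the point has $y=0$ and $\sum x_i^p=0$. The vector $(x_i)$ is also an eigenvector of a non-central element $g$.

- If $g$ is diagonal, its eigenvalues are distinct, so $(x_i)$ is a multiple of a coordinate vector.
- Otherwise $g$ permutes the coordinates cyclically up to $p$-th roots of unity, and its eigenvalues are $p$-th roots of unity. Then all the $x_i^p$ are equal.

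In both cases $\sum x_i^p\ne0$, a contradiction. Thus $e_G(X)\ge2$, which attains Theorem 1(a). Taking powers of $X$, we see that the Kollár–Zhuang inequality fails for non-abelian groups by a factor of at least $2$, even on Fano varieties.

**Example 8.4 (lower bounds in all dimensions).** The group $(\mathbb Z/p)^2$ acts on $\mathbb P^{p-1}$ without fixed points, by the cyclic shift and the diagonal matrix above. So $\mathbb Z/p^v\times(\mathbb Z/p)^{2m}$ acts on $p^v$ disjoint copies of $(\mathbb P^{p-1})^m$ with all orbits of length at least $p^{v+m}$, while $\chi(\mathcal O)=p^v$. Hence Theorem 1(c) is optimal up to a factor $O(\log n)$.

Finally, the dihedral group $D$ of order $8$ acts faithfully on $\mathbb P^1$, so $D^n\subset\mathrm{Cr}_n(\mathbb C)$. An abelian subgroup of $D^n$ projects to a proper subgroup of each factor, so it has index at least $2^n$. The optimal uniform constant in Theorem 2(b) therefore lies between $2^n$ and $(8n)^{16n}$.
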